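\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Dense pseudorandom $K_s$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nib}[1]{\noindent {\bf #1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\one}{\mathbf{1}}
\def\qed{\hfill $\Box$}

\begin{document}
\maketitle

\begin{abstract}
A $d$-regular graph is optimally pseudorandom if all its non-trivial eigenvalues are $O(\sqrt d)$. We consider how dense such a graph on $n$ vertices can be if it contains no $K_s$. For every fixed $s\ge3$ we give an explicit construction of density $\Theta(n^{-1/s})$. The $K_s$-free process stops at density $n^{-2/(s+1)+o(1)}$, and the densest general construction previously known to us, due to Bishnoi, Ihringer and Pepe, has density $\Theta(n^{-1/(s-1)})$. Cliques are excluded by comparing two computations of the Pfaffian of a matrix of polynomials. We also give a short construction for $s=4$, based on the split Cayley hexagon, that attains the best possible density $\Theta(n^{-1/5})$.
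\end{abstract}

\section{Introduction}

Many problems in extremal combinatorics call for a graph that avoids a fixed subgraph $H$, has many edges, and distributes those edges as a random graph would. The $H$-free process is a general way to produce one: edges are added in random order, and any edge that would complete a copy of $H$ is rejected. Bohman and Keevash \cite{BK} showed that for strictly $2$-balanced $H$ the resulting graph resembles a uniform random graph for a long initial period, apart from the absence of $H$. When $H=K_s$ their analysis reaches edge density of order
$$n^{-2/(s+1)}(\log n)^{1/\left(\binom s2-1\right)}.$$
They conjectured that the process gains only a constant factor after this, and a proof is given in the recent preprint \cite{MaxDeg}. This leaves the underlying question: how dense can a $K_s$-free graph be while still looking random?

The standard way to make the question precise uses eigenvalues. An {\em $(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which every adjacency eigenvalue other than the largest has absolute value at most $\lambda$. If $d\le n/2$ then $\lambda=\Omega(\sqrt d)$, and a family with $\lambda=O(\sqrt d)$ is called {\em optimally pseudorandom}. The survey \cite{KS} is an introduction to the subject. A $K_s$-free $(n,d,\lambda)$-graph satisfies $\lambda=\Omega(d^{s-1}/n^{s-2})$ (see Sudakov, Szab\'o and Vu \cite{SSV}), so an optimally pseudorandom one has density
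\begin{equation}\label{eq:upper}
d/n=O\big(n^{-1/(2s-3)}\big).
\end{equation}
Whether this can be attained is a long-standing problem. Alon \cite{A} showed in 1994 that it can for triangles, and other triangle-free examples were later found by Kopparty \cite{Ko} and, up to a logarithmic factor in $\lambda$, by Conlon \cite{C}.

For general $s$, Alon and Krivelevich \cite{AK} obtained density $\Theta(n^{-1/(s-2)})$ in 1997, using orthogonality in a finite projective space. More than twenty years later Bishnoi, Ihringer and Pepe \cite{BIP} improved this to $\Theta(n^{-1/(s-1)})$, and Mattheus and Pavese \cite{MP} found a second family of that density. Interest in the problem increased when Mubayi and Verstra\"ete \cite{MuV} showed that graphs attaining (\ref{eq:upper}) would determine the Ramsey numbers $R(s,t)$ up to polylogarithmic factors. That consequence has since been obtained by Mattheus and Verstraete \cite{MaV} for $s=4$ and by Brada\v c \cite{Br} for all $s$. However, their graphs are not optimally pseudorandom. The account of the spectral problem in \cite{Br} gives nothing denser than \cite{BIP}, and we know of no later improvement for $s\ge5$.

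\subsection{Results I: general cliques}

Our main theorem improves the exponent for every $s\ge4$.

\begin{theo}\label{main}
For every $s\ge3$ and every power of two $q\ge8$ there is an explicit $K_s$-free $(n,d,\lambda)$-graph with $q^s/2\le n\le q^s$,
$$d\ge \tfrac14\, n^{1-1/s}\qquad\mbox{and}\qquad \lambda\le s\sqrt d .$$
\end{theo}
\noindent
For $s=3$ this gives another proof of Alon's theorem. For $s\ge4$ it falls short of (\ref{eq:upper}), and we do not determine the optimal exponent when $s\ge5$.

The theorem can also be expressed in terms of edge distribution. Call a graph {\em $(p,\beta)$-jumbled} if $|e(A,B)-p|A||B||\le\beta\sqrt{|A||B|}$ for all vertex sets $A$ and $B$, where $e(A,B)$ counts adjacent pairs in $A\times B$. The argument behind (\ref{eq:upper}) finds a $K_s$ whenever $\beta$ is at most a small constant multiple of $p^{s-1}n$. The graphs of \cite{BIP} show that $\beta=O(p^{s/2}n)$ does not suffice, and we strengthen this as follows.

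\begin{coro}\label{jumbled}
For fixed $s\ge3$ and all large $n$ there is a $K_s$-free $(p,\beta)$-jumbled graph on $n$ vertices with $p=\Theta(n^{-1/s})$ and $\beta=O(p^{(s+1)/2}n)$.
\end{coro}

\subsection{Results II: the case $s=4$}

A different construction closes the gap for $K_4$.

\begin{theo}\label{k4}
For every prime power $q\equiv5\pmod 6$ there is an explicit $K_4$-free $(n,d,\lambda)$-graph with $n=q^5$, $d=(q^2-1)^2/2$ and $\lambda\le19\sqrt d$. In particular, (\ref{eq:upper}) is tight for $s=4$.
\end{theo}
\noindent
The proof is given in full, but we make no claim of priority for Theorem \ref{k4}. We have an uncertain recollection that the split Cayley hexagon has recently been used for the same purpose, although we cannot supply a reference. The proof of Theorem \ref{main} does not depend on it.

Both theorems give graphs with no large cut, by the argument Alon \cite{A2} used for triangles.

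\begin{coro}\label{cuts}
For fixed $s\ge3$ and infinitely many $m$ there is a $K_s$-free graph with $m$ edges in which every cut has at most $m/2+O(m^{3/4+1/(8s-4)})$ edges. For $s=4$ the error term can be taken to be $O(m^{7/9})$.
\end{coro}

\subsection{Organisation of the paper}

The next section explains informally why the graphs in Theorem \ref{main} should have no $K_s$. We define them in Section 3 and bound their clique number. Section 4 treats their eigenvalues and completes the proof of Theorem \ref{main}. Section 5 proves Theorem \ref{k4}, and Section 6 deduces the two corollaries. We end with some remarks on the remaining gap.

\subsection{Terminology and notation}

Constants in asymptotic notation may depend on $s$. We write $I$ for an identity matrix, $J$ for an all-ones matrix and $\one$ for an all-ones vector. Norms of matrices are Euclidean operator norms. A $d$-regular graph on $n$ vertices is an $(n,d,\lambda)$-graph exactly when its adjacency matrix has norm at most $\lambda$ on $\one^\perp$.

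In Sections 2--4, $q$ is a power of two and $\tr:\F_q\to\F_2$ is the absolute trace. If $f=X^m+aX^{m-1}+\cdots$ is a monic polynomial over $\F_q$ we write $c(f)=a$, and we set $c(1)=0$. For monic $f$ and $g$ we then have
\begin{equation}\label{eq:additive}
c(fg)=c(f)+c(g).
\end{equation}

\section{A parity obstruction}

This section is motivation only, and nothing in it is used in the proofs.

The graph of Alon and Krivelevich excludes $K_s$ by dimension: there are no $s$ pairwise orthogonal non-isotropic vectors in $\F_q^{s-1}$. Bishnoi, Ihringer and Pepe work one dimension higher. There a copy of $K_s$ is an orthogonal basis, which determines the discriminant of the form, and so all copies can be removed by discarding about half of the vertices. We gain a further dimension by discarding half of the {\em edges}.

Suppose that $s$ is even and that $\omega$ is a symplectic form on $\F_q^s$. Join $x$ to $y$ when $\omega(x,y)=1$. This graph has about $q^s$ vertices and density about $1/q$, as we want, but it has many copies of $K_s$. Each copy $x_1,\dots,x_s$ has Gram matrix $J-I$, which is its own inverse in characteristic two. Hence the copy is a basis, and the bivector $\sum_{a<b}x_a\wedge x_b$ is the inverse of $\omega$. So for any second alternating form $\omega'$, the sum
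$$\sum_{a<b}\omega'(x_a,x_b)$$
is the same for every copy. If this value has trace $1$, then keeping only the edges with $\tr\omega'(x,y)=0$ destroys every $K_s$. The idea of using a trace condition to contradict an additive identity appears, for triangles, in Kopparty's construction \cite{Ko}.

The form $\omega'$ has to be chosen so that the deletion does not create large eigenvalues. For this it is natural to ask that every non-zero linear combination of $\omega$ and $\omega'$ be non-degenerate. We therefore obtain both forms from a single determinant over the field $\F_{q^{s/2}}$.

\section{Pfaffians and cliques}

Fix an integer $j\ge2$ and a power of two $q\ge8$, and write $Q=q^j$. Half of the elements of $\F_Q$ have absolute trace $1$, while at most $2\sqrt Q<Q/2$ lie in proper subfields containing $\F_q$. So we can choose $\theta$ of absolute trace $1$ with $\F_Q=\F_q(\theta)$. Let $\pi\in\F_q[X]$ be its minimal polynomial. Then $\pi$ is monic and irreducible of degree $j$. Since $c(\pi)$ is the trace of $\theta$ from $\F_Q$ to $\F_q$, we have
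\begin{equation}\label{eq:pi}
\tr c(\pi)=1.
\end{equation}
Define
$$\mc P=\{f\in\F_q[X]: f\mbox{ is monic},\ \deg f=j-1,\ \tr c(f)=1\},\qquad D=\{f(\theta):f\in\mc P\}.$$
Evaluation at $\theta$ is injective on polynomials of degree less than $j$. Thus $0\notin D$, and $D$ has size
$$h=q^{j-1}/2.$$

For $x,y\in\F_Q^2$ write $[x,y]=x_1y_2+x_2y_1$. In characteristic two this is the determinant, and it is both symmetric and alternating. We define two graphs.
\begin{itemize}
\item $G_{2j}$ has vertex set $\F_Q^2\setminus\{0\}$, with $x$ adjacent to $y$ when $[x,y]\in D$.
\item $G_{2j-1}$ is the subgraph of $G_{2j}$ induced by the neighbourhood of $(1,0)$.
\end{itemize}
There are no loops, as $[x,x]=0\notin D$. Varying $j$, we obtain a graph $G_s$ for every $s\ge3$.

\begin{lemma}\label{free}
For every $s\ge3$ the graph $G_s$ is $K_s$-free.
\end{lemma}

\nib{Proof.}
A copy of $K_{2j-1}$ in $G_{2j-1}$ forms a $K_{2j}$ together with $(1,0)$, so it is enough to consider $s=2j$. Suppose that $x^1,\dots,x^{2j}$ is a clique in $G_{2j}$. For $a\ne b$ let $f_{ab}$ be the unique member of $\mc P$ with $f_{ab}(\theta)=[x^a,x^b]$, and put $f_{aa}=0$. Then $F=(f_{ab})$ is an alternating matrix over $\F_q[X]$. Its Pfaffian satisfies $(\Pf F)^2=\det F$, and in characteristic two it is given by
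$$\Pf F=\sum_M\prod_{ab\in M}f_{ab},$$
where $M$ ranges over the perfect matchings of $\{1,\dots,2j\}$.

Each product is monic of degree $j(j-1)$, and by (\ref{eq:additive}) its value of $\tr c$ is $j$ modulo $2$. The number of perfect matchings is $1\cdot3\cdots(2j-1)$, which is odd. Therefore $\Pf F$ is monic of degree $j(j-1)$, and
\begin{equation}\label{eq:first}
\tr c(\Pf F)\equiv j\pmod 2.
\end{equation}

On the other hand, the reduction of $F$ modulo $\pi$ is the matrix $([x^a,x^b])$ over $\F_Q$, which has rank at most $2$. So at least $2j-2$ diagonal entries in the Smith normal form of $F$ are divisible by $\pi$. It follows that $\pi^{2j-2}$ divides $\det F$, and so $\pi^{j-1}$ divides $\Pf F$. These last two polynomials are monic of the same degree, so
$$\Pf F=\pi^{j-1}.$$
Now (\ref{eq:additive}) and (\ref{eq:pi}) give $\tr c(\Pf F)\equiv j-1\pmod2$, which contradicts (\ref{eq:first}). \qed

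\section{Eigenvalues}

We decompose the adjacency matrix using additive characters when $s$ is odd and multiplicative characters when $s$ is even. The odd case is elementary.

\begin{lemma}\label{odd}
$G_{2j-1}$ is an $(n,d,\lambda)$-graph with $n=Qh$, $d=h^2$ and $\lambda=(j+1)h$.
\end{lemma}

\nib{Proof.}
The neighbours of $(1,0)$ are the vectors whose second coordinate lies in $D$. Each can be written uniquely as $(ta,t)$ with $t\in D$ and $a\in\F_Q$, and we label it by the pair $(a,t)$. Then $(a,t)$ is adjacent to $(a',t')$ exactly when
$$tt'(a+a')\in D.$$
For each of the $h$ choices of $t'$ there are $h$ suitable values of $a'$. This gives the stated values of $n$ and $d$.

For $z\in\F_Q$ let $\ell(z)\in\F_q$ be the coefficient of $\theta^{j-1}$ when $z$ is expanded in the basis $1,\theta,\dots,\theta^{j-1}$. Then $\psi(z)=(-1)^{\tr \ell(z)}$ is a non-trivial additive character of $\F_Q$. If $f$ is monic of degree $j-1$ and $z=f(\theta)$, then $\ell(\theta z)=c(\pi)+c(f)$. By (\ref{eq:pi}) we therefore have
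$$D=\{z: \ell(z)=1,\ \tr \ell(\theta z)=0\}.$$
This is a coset of the additive subgroup $D_0=\{z:\ell(z)=0,\ \tr \ell(\theta z)=0\}$, which has index $2q$. The character $z\mapsto\psi(\eta z)$ is trivial on $D_0$ for each of the $2q$ elements $\eta$ of
$$E=\F_q\cup(\theta+\F_q),$$
and hence for no other $\eta$. So the sum $\widehat D(\eta)=\sum_{z\in D}\psi(\eta z)$ equals $\pm h$ for $\eta\in E$ and vanishes otherwise.

For $\xi\in\F_Q$ let $W_\xi$ be the space of functions of the form $(a,t)\mapsto\psi(\xi a)g(t)$. These spaces give an orthogonal decomposition of the functions on the vertex set. Substituting $a'=a+z/(tt')$ with $z\in D$, we see that the adjacency matrix preserves $W_\xi$ and acts on $g$ by the real symmetric matrix
$$B_\xi(t,t')=\widehat D\big(\xi/(tt')\big),\qquad t,t'\in D.$$
We have $B_0=hJ$, which contributes the trivial eigenvalue $h^2$ and otherwise only zeros.

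Now fix $\xi\ne0$ and $t\in D$, and put $w=\xi/t$. We count the $t'\in D$ with $w/t'\in E$. If $w/t'=u\in\F_q$ then $u=\ell(ut')=\ell(w)$, which allows at most one $t'$. Suppose instead that $w/t'=\theta+u$ with $u\in\F_q$. Write $t'=f(\theta)$ with $f\in\mc P$, and $w=r(\theta)$ with $r\in\F_q[X]$ of degree less than $j$. The polynomials $(X+u)f$ and $\pi+r$ are monic of degree $j$ and agree at $\theta$, so they are equal. Thus $u$ is a root of $\pi+r$, which allows at most $j$ values of $t'$.

Every row of $B_\xi$ therefore has at most $j+1$ non-zero entries, each of absolute value $h$. So all its eigenvalues have absolute value at most $(j+1)h$. \qed

\medskip
For the even case we need the Riemann hypothesis for function fields, in the following standard form. It is the case of Weil's theorem for a character that depends on the residue modulo $\pi$ and on one coefficient after the leading one; see \cite[Appendix V]{W} and \cite{R}.

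\begin{theo}[Weil]\label{weil}
Let $\chi$ be a non-trivial character of $\F_Q^*$, extended by $\chi(0)=0$, and let $\phi$ be any additive character of $\F_q$. Then
$$\sum_{f\ \mathrm{monic}}\chi(f(\theta))\,\phi(c(f))\,z^{\deg f}=\prod_{i=1}^{k}(1-\gamma_iz)$$
for some $k\le j$ and complex numbers $\gamma_i$ with $|\gamma_i|\le\sqrt q$.
\end{theo}

\begin{lemma}\label{even}
$G_{2j}$ is an $(n,d,\lambda)$-graph with $n=Q^2-1$, $d=Qh$ and $\lambda=jq^{j-1/2}$.
\end{lemma}

\nib{Proof.}
For $x\ne0$ the linear form $[x,\cdot\,]$ takes each value $Q$ times, so every degree is $Qh$.

For a character $\chi$ of $\F_Q^*$ put $S(\chi)=\sum_{z\in D}\chi(z)$. Then
$$S(\chi)=\frac12\sum_{\substack{f\ \mathrm{monic}\\ \deg f=j-1}}\chi(f(\theta))\big(1-(-1)^{\tr c(f)}\big).$$
The coefficient of $z^{j-1}$ in Theorem \ref{weil} has absolute value at most $\binom{k}{j-1}q^{(j-1)/2}\le jq^{(j-1)/2}$. Applying this with $\phi$ trivial and with $\phi=(-1)^{\tr}$ gives
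\begin{equation}\label{eq:S}
|S(\chi)|\le jq^{(j-1)/2}\qquad\mbox{for all non-trivial }\chi.
\end{equation}

Let $A$ be the adjacency matrix. Let $U_\chi$ be the space of complex functions $g$ on the vertex set with $g(tx)=\chi(t)g(x)$ for all $t\in\F_Q^*$. These spaces give an orthogonal decomposition of all functions. Since $[tx,y]=[x,ty]$, the matrix $A$ maps $U_\chi$ into $U_{\bar\chi}$. Different spaces thus have orthogonal images, and it is enough to bound $A$ on each separately.

Choose a set $R$ of representatives for the $Q+1$ one-dimensional subspaces of $\F_Q^2$. Restriction to $R$ identifies every $U_\chi$ with $\mathbb C^R$, and scales all norms by the same factor. For $g\in U_\chi$ and $x\in R$ we have
$$(Ag)(x)=\sum_{y\in R\setminus\{x\}}\ \sum_{t:\,t[x,y]\in D}\chi(t)g(y)=S(\chi)\sum_{y\in R}C_\chi(x,y)g(y),$$
where $C_\chi(x,y)=\bar\chi([x,y])$ for $x\ne y$ and $C_\chi(x,x)=0$.

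If $\chi$ is trivial then $S(\chi)C_\chi=h(J-I)$. This has the trivial eigenvalue $Qh$, and its other eigenvalues equal $-h$. Now suppose that $\chi$ is non-trivial. For distinct $x,x'\in R$, the ratio $[x',y]/[x,y]$ takes every value of $\F_Q^*$ exactly once as $y$ ranges over $R\setminus\{x,x'\}$. So the rows of $C_\chi$ are orthogonal, and $C_\chi C_\chi^*=QI$. By (\ref{eq:S}), the norm of $A$ on $U_\chi$ is $\sqrt Q\,|S(\chi)|\le jq^{j-1/2}$. As $h\le jq^{j-1/2}$, the lemma follows. \qed

\medskip
\nib{Proof of Theorem \ref{main}.}
The graph $G_s$ is $K_s$-free by Lemma \ref{free}. If $s=2j$ then Lemma \ref{even} gives
$$n=q^s-1,\qquad d=q^{s-1}/2,\qquad \lambda=j\sqrt{2d}\le s\sqrt d.$$
If $s=2j-1$ then Lemma \ref{odd} gives
$$n=q^s/2,\qquad d=q^{s-1}/4,\qquad \lambda=(j+1)\sqrt d\le s\sqrt d.$$
In both cases $n\le q^s$, so $d\ge n^{1-1/s}/4$. \qed

\section{The hexagon graph}

In this section $q\equiv5\pmod6$. Our plan is to find a geometric graph in which every $K_4$ contains a triangle of a degenerate kind, and then to remove the degenerate triangles by a two-colouring. This plan is modelled on the constructions of Conlon \cite{C} and of Mattheus and Verstraete \cite{MaV}. Our colouring is deterministic, and resembles the splitting of the generators into two classes in Alon's construction \cite{A}.

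We first recall the split Cayley hexagon of Tits \cite{T}. Write vectors of $\F_q^7$ as $x=(\alpha,u,v)$ with $\alpha\in\F_q$ and $u,v\in\F_q^3$. Call a subspace {\em null} if any two of its vectors $x=(\alpha,u,v)$ and $x'=(\alpha',u',v')$, not necessarily distinct, satisfy
\begin{equation}\label{eq:null}
u\cdot v'=u'\cdot v=-\alpha\alpha'
\end{equation}
and also $\alpha'u-\alpha u'=v\times v'$ and $\alpha'v-\alpha v'=u\times u'$. These equations say that $xx'=0$ when $x$ and $x'$ are regarded as split octonions of trace zero. The {\em points} and {\em lines} of the hexagon are the null subspaces of dimensions one and two. All distances below are measured in their bipartite incidence graph. We use the following classical facts; see \cite{VM} for the first three and \cite[Section 6.5]{BCN} for the last.
\begin{itemize}
\item[(H1)] The incidence graph is $(q+1)$-regular, with diameter $6$ and girth $12$.
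\item[(H2)] Two points are at distance $6$ if and only if they are not orthogonal under the form $b(x,x')=2\alpha\alpha'+u\cdot v'+u'\cdot v$.
\item[(H3)] The automorphism group of the hexagon is transitive on the $12$-cycles of the incidence graph with a specified starting line and direction.
\item[(H4)] If $N_0$ is the line--point incidence matrix, then the second largest eigenvalue of $N_0N_0^T$ is $3q$.
\end{itemize}
By (H1), a non-backtracking walk of length at most $6$ is a shortest path, and shortest paths of length at most $5$ are unique. So two lines $L$ and $L'$ at distance $4$ are met by a unique common line, which we call their {\em transversal}. We write $p(L,L')$ for the point where the transversal meets $L$.

\begin{lemma}\label{hex}
Among any four lines that are pairwise at distance $4$, there are three that meet a common line.
\end{lemma}

\nib{Proof.}
Suppose that $L_0,L_1,L_2,L_3$ is a counterexample. We claim that
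\begin{equation}\label{eq:distinct}
p(L_a,L_b)\ne p(L_a,L_c)\qquad\mbox{whenever $a,b,c$ are distinct.}
\end{equation}
Indeed, the transversals from $L_a$ to $L_b$ and to $L_c$ are different by assumption. If they met $L_a$ in the same point, they would give a non-backtracking walk of length $6$ from $L_b$ to $L_c$. This is impossible, as those lines are at distance $4$.

By (\ref{eq:distinct}), the three shortest paths between $L_1$, $L_2$ and $L_3$ form a closed non-backtracking walk of length $12$, which must be a cycle. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\F_q^3$, and put $e_i=(0,\epsilon_i,0)$ and $f_i=(0,0,\epsilon_i)$. The subspace $\langle e_i,f_k\rangle$ is a line whenever $i\ne k$, so $e_1,f_3,e_2,f_1,e_3,f_2$ span the successive points of a $12$-cycle. By (H3) we may assume that
$$L_i=\langle e_i,f_{i+1}\rangle\qquad\mbox{for } i=1,2,3,$$
and that $\langle e_i\rangle$ and $\langle f_{i+1}\rangle$ are the two points $p(L_i,L_k)$ with $k\in\{1,2,3\}\setminus\{i\}$. Here and below the indices $1,2,3$ are read cyclically.

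Put $p_i=p(L_0,L_i)$. By (\ref{eq:distinct}) the points $p_1,p_2,p_3$ are distinct, and $p(L_i,L_0)$ is neither $\langle e_i\rangle$ nor $\langle f_{i+1}\rangle$. Each of these last two points is therefore at distance $4$ from $p_i$, and at distance $6$ from every other point of $L_0$. Now $b(x,e_i)=v_i$ and $b(x,f_{i+1})=u_{i+1}$. So (H2) shows that the coordinate functions $v_i$ and $u_{i+1}$, restricted to $L_0$, both have kernel exactly $p_i$.

Choose a basis $(\alpha,u,v)$, $(\alpha',u',v')$ of $L_0$, and define a $3\times3$ matrix $Z$ by
$$Z_{ik}=u_iv'_k-u'_iv_k.$$
An entry $Z_{ik}$ vanishes exactly when the coordinate functions $u_i$ and $v_k$ are linearly dependent on $L_0$, which happens exactly when $p_{i-1}=p_k$. Thus
$$Z_{i+1,i}=0\qquad\mbox{and}\qquad z_i:=Z_{ii}\ne0\qquad\mbox{for } i=1,2,3.$$
In particular $Z_{ik}Z_{ki}=0$ whenever $i\ne k$. Using (\ref{eq:null}), including its consequences $u\cdot v=-\alpha^2$ and $u'\cdot v'=-\alpha'^2$, we obtain
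\begin{align*}
z_1+z_2+z_3&=u\cdot v'-u'\cdot v=0,\\
z_1^2+z_2^2+z_3^2&=\sum_{i,k}Z_{ik}Z_{ki}=(u\cdot v')^2-2(u\cdot v)(u'\cdot v')+(u'\cdot v)^2=0.
\end{align*}
As $q$ is odd, eliminating $z_3$ gives $z_1^2+z_1z_2+z_2^2=0$. The characteristic is not $3$, so $z_1/z_2$ has multiplicative order $3$. This is impossible, since $3$ does not divide $q-1$. \qed

\medskip
\nib{Proof of Theorem \ref{k4}.}
Fix a line $L_\infty$. Let $\mc L$ be the set of lines at distance $6$ from it, and $\mc X$ the set of points at distance $5$ from it. By (H1) we have $|\mc X|=(q+1)q^4$, every point of $\mc X$ lies on exactly $q$ lines of $\mc L$, and all $q+1$ points of a line in $\mc L$ belong to $\mc X$. Hence $|\mc L|=q^5$.

Colour half of the points of $L_\infty$ red and the other half blue. Give each point of $\mc X$ the colour of the point of $L_\infty$ that lies on its shortest path to $L_\infty$. Distinct points of a line $L\in\mc L$ lead to distinct points of $L_\infty$, since otherwise there would be two paths of length $5$ from $L$ to one point. So every line of $\mc L$ has $(q+1)/2$ points of each colour.

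Define a graph $G$ on $\mc L$ by joining $L$ to $L'$ if they are at distance $4$, their transversal belongs to $\mc L$, and the points $p(L,L')$ and $p(L',L)$ have different colours. If $G$ contained a $K_4$, then by Lemma \ref{hex} three of its vertices would meet a common line. That line would be the transversal of all three pairs, so the three points of intersection would have pairwise different colours. There are only two colours, so $G$ is $K_4$-free.

Let $N_1$ and $N_2$ be the incidence matrices between $\mc L$ and the red and blue points of $\mc X$ respectively, and put
$$M_i=N_iN_i^T-\tfrac{q+1}2I.$$
Then $M_i$ is the adjacency matrix of the relation of meeting in a point of the $i$th colour, and its row sums are $(q+1)(q-1)/2$. By uniqueness of shortest paths, the adjacency matrix of $G$ is $M_1M_2+M_2M_1$. So $G$ is regular of degree $d=(q^2-1)^2/2$.

The matrix $N_1N_1^T+N_2N_2^T$ is a principal submatrix of $N_0N_0^T$. By (H4) and interlacing, it has at most one eigenvalue greater than $3q$. The vector $\one$ has eigenvalue $q(q+1)>3q$, so all eigenvalues on $\one^\perp$ are at most $3q$. Each $N_iN_i^T$ is positive semidefinite and preserves $\one^\perp$, so its eigenvalues there lie in $[0,3q]$. Thus each $M_i$ has norm at most $5q/2$ on $\one^\perp$. The non-trivial eigenvalues of $G$ therefore have absolute value at most $25q^2/2$, which is at most $19\sqrt d$ for $q\ge5$. \qed

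\section{Edge distribution and cuts}

\nib{Proof of Corollary \ref{jumbled}.}
Let $q$ be the least power of two with $q^s\ge2n$. Theorem \ref{main} gives a $K_s$-free $(N,d,\lambda)$-graph with $n\le N=O(n)$, $p:=d/N=\Theta(1/q)$ and $\lambda=O(q^{(s-1)/2})$. By the expander mixing lemma (see \cite{KS}) this graph is $(p,\lambda)$-jumbled, and hence so is any induced subgraph on $n$ vertices. It remains to note that $q=\Theta(n^{1/s})$ and $p^{(s+1)/2}n=\Theta(q^{(s-1)/2})$. \qed

\medskip
\nib{Proof of Corollary \ref{cuts}.}
Consider an $(n,d,\lambda)$-graph with $m$ edges and adjacency matrix $A$. The cut defined by $x\in\{-1,1\}^n$ has $m/2-x^TAx/4\le m/2+\lambda n/4$ edges. In Theorem \ref{main} we have $m=\Theta(q^{2s-1})$ and $\lambda n=O(q^{(3s-1)/2})$, and $\frac{3s-1}{4s-2}=\frac34+\frac1{8s-4}$. In Theorem \ref{k4} we have $m=\Theta(q^9)$ and $\lambda n=O(q^7)$. \qed

\section{Concluding remarks}

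For $s\ge5$, the largest density of a family of optimally pseudorandom $K_s$-free graphs is now known to lie between the orders $n^{-1/s}$ and $n^{-1/(2s-3)}$. The lower value is a natural threshold for two reasons.

The first concerns Ramsey numbers. The sampling argument of \cite{MuV} turns a $K_s$-free $(n,d,\lambda)$-graph into one with about $n/\lambda$ vertices and independence number about $n/d$, up to logarithmic factors. For our graphs this gives $R(s,t)\ge t^{(s+1)/2-o(1)}$. This is weaker than the bound in \cite{Br}, but it is exactly the exponent that the $K_s$-free process gives in \cite{BK}, which the graphs of \cite{AK,BIP,MP} do not reach by this route.

The second concerns neighbourhoods. We obtained $G_{2j-1}$ as a neighbourhood in $G_{2j}$, and it was again optimally pseudorandom. Suppose that a $K_s$-free graph of density $p$ retains this property, with density $\Theta(p)$, through $s-3$ successive neighbourhoods. The result is an optimally pseudorandom triangle-free graph on $\Theta(p^{s-3}n)$ vertices. Then (\ref{eq:upper}) gives $p^{s-3}n=O(p^{-3})$, that is, $p=O(n^{-1/s})$. So any denser construction must lose this property at some stage, as the graph of Section 5 necessarily does. It would be very interesting to find such a construction for $K_5$.

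\end{document}
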